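\documentclass[aps,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Scaling invariance from limited to unlimited diffusion without the random phase hypothesis:\\ the dissipative standard mapping up to time $\epsilon^{5-\eta}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The scaling law for the transition from limited to unlimited diffusion in the dissipative standard mapping is usually derived by assuming independent phases. We prove it for the deterministic mapping. For most large values of the nonlinearity $\epsilon$, the distribution of the action is close in total variation to its random phase prediction. This holds up to time $\epsilon^{3-\eta}$ for every dissipation $\gamma\le1/2$, and up to time $\epsilon^{5-\eta}$ for $\gamma$ below $\epsilon^{-2-\eta}$, with $\eta>0$ arbitrarily small. The growth, the crossover and the saturation, with their five critical exponents, follow for $\gamma$ almost as small as $\epsilon^{-5}$. At $\gamma=0$ we obtain, for most parameters, a local limit theorem up to time $\epsilon^{5-\eta}$, whereas the known central limit theorem requires $n\ll\epsilon^{1/4}$.
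\end{abstract}

\maketitle

The description of chaotic diffusion by critical exponents, developed for the Fermi-Ulam model \cite{LMS}, was carried over to the dissipative standard mapping through simulations and scaling hypotheses \cite{ORL}. Leonel, Kuwana, Yoshida and de Oliveira \cite{Source} recovered the exponents from a diffusion equation (see also \cite{Review}). Their derivation assumes that phase and action are statistically independent, which is the random phase hypothesis \cite{Chirikov}. The hypothesis is delicate, because accelerator modes and sinks can trap orbits at large nonlinearity \cite{Chirikov,ZE}. The closest rigorous result we know is that of Blumenthal, De Simoi and Zhang \cite{BDZ}, following \cite{Blumenthal}. It is a central limit theorem for the conservative mapping, valid for all large nonlinearities $\epsilon$ and times $n=o(\epsilon^{1/4})$. Positive Lyapunov exponents have been proved with noise \cite{BXY} and recently without it \cite{OpenAI,Slijepcevic}, but those theorems do not give the distribution of the action.

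This letter removes the hypothesis for the mapping $F$ given by
\begin{equation}
I_{n+1}=bI_n+\epsilon\cos\theta_n,\qquad \theta_{n+1}=\theta_n+I_{n+1},\qquad b=1-\gamma .
\end{equation}
As in \cite{Source}, $I_0$ is fixed and $\theta_0$ is uniform on the circle. The {\it random phase law} is the law of $b^nI_0+\epsilon\sum_{j<n}b^j\cos\phi_j$, with independent uniform $\phi_j$. Distances between laws are always in total variation.

\medskip
\noindent{\bf Theorem.} {\it For each $0<\eta<1/2$ there is $c>0$ such that the following holds for all large $K$, uniformly in $\gamma\in[0,1/2]$. Put
\[
{\rm (A)}\quad N=\lfloor K^{3-\eta}\rfloor\ \hbox{ if }\gamma>K^{-2-\eta},\qquad
{\rm (B)}\quad N=\lfloor K^{5-\eta}\rfloor\ \hbox{ if }\gamma\le K^{-2-\eta},
\]
and $T=\min(N,\lceil1/\gamma\rceil)$. There is a set $\mathcal E\subset[K,K+1]$, depending on $\gamma$ and of measure at most $K^{-c}$, such that for $\epsilon\in[K,K+1]\setminus\mathcal E$, $|I_0|\le K^{1+c}\sqrt T$ and $n\le N$, the law of $I_n$ is within $K^{-c}$ of the random phase law.}
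\medskip

The proof has four steps. We first identify the resonances that can spoil hyperbolicity and show that, averaged over $\epsilon$, they occupy a fraction about $K^{-3}$ of the phase space in case (A) and $K^{-5}$ in case (B). We then prove the law for an auxiliary chain, which has a tiny noise and whose phase is reset wherever expansion fails. Next we show that resets are unlikely before time $N$. Finally we remove the noise by a change of the initial phase. Several tools are borrowed: coding at large nonlinearity \cite{AA}, Wegner estimates and elimination of multiple resonances \cite{Wegner,FS}, parameter exclusion \cite{BC}, measures on unstable curves and their coupling \cite{Dolgopyat,BDZ}, bounded complexity of curves before they expand \cite{Yomdin}, and shadowing \cite{GHYS}.

We set
\[
\lambda=K^\delta,\qquad\sigma=K^{-20},\qquad R=\lambda^2K\sqrt T ,
\]
where $\delta>0$ is small and will be fixed in terms of $\eta$. Constants $C$, the symbol $O(\cdot)$ and the word ``bounded'' allow dependence on $\delta$. The letter $\ell$ denotes a fixed power of $\ln K$ that may change from line to line. We write $X\preceq Y$ if $X\le\lambda^{C_0}Y$ for large $K$, with $C_0$ {\it independent of} $\delta$. The norm $\|\cdot\|$ of a measure or density is its total variation or $L^1$ norm.

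We need one fact about the random phase density $u_t$ at times $t\ge10$:
\begin{equation}
\|u_t'\|\le\frac{C}{K\sqrt{\min(t,T)}},\qquad \|u_t''\|\le\frac{C}{K^2\min(t,T)} .
\label{smooth}
\end{equation}
Indeed, the last $r=\max(10,\min(t,T))$ kicks have coefficients $b^j\ge2^{-10}$. Since $|J_0(q)|\le(1+q^2/C)^{-1/4}$ and $|J_0'(q)|\le|q|/2$, the characteristic function $\varphi$ of their sum divided by $K\sqrt r$ obeys $|\varphi|+|\varphi'|\le C(1+|q|)^{-7/2}$. Hence $q\varphi$ and $q^2\varphi$ are bounded in the Sobolev space $H^1$, and their inverse transforms are bounded in $L^1$. Further convolutions do not increase these norms.

We begin with the resonances. A {\it noisy orbit} is obtained by adding to $(\theta,I)$, before each iteration, an independent vector uniform in the disc of radius $\sigma$. Its phases, taken after the noise and lifted to $\mathbb R$, satisfy
\begin{equation}
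\theta_{j+1}+b\theta_{j-1}=(1+b)\theta_j+\epsilon\cos\theta_j+\zeta_j,
\label{rec}
\end{equation}
where $\zeta_j=O(\sigma)$ depends only on the noise. The linearization is $H\psi=0$, with
\[
(H\psi)_j=V_j\psi_j-\psi_{j+1}-b\psi_{j-1},\qquad V_j=1+b-\epsilon\sin\theta_j .
\]
A time $j$ is {\it critical} if $K|\sin\theta_j|<\lambda$, and {\it strong} if $|\sin\theta_j|\ge1/(4\lambda)$. At noncritical times $|V_j|\ge\lambda-2$. Fix a bounded $m$ with $(\lambda/2)^{m-1}\ge K^8$. A {\it group} is a maximal sequence of critical times with gaps at most $m$.

For a critical $j$, let $j^+$ be the next critical time or $j+m$, whichever comes first. The times strictly between $j$ and $j^+$ form a {\it leg}. Let $G^+$ be the determinant of $H$ on this leg, and let $v^+=b/(V_{j+1}-b/(V_{j+2}-\cdots))$ be the continued fraction along it. For an empty leg, $G^+=1$ and $v^+=0$. Define $j^-$, $G^-$ and $v^-$ in the same way toward the past. Each $|G^\pm|$ is comparable to $\prod|V_i|$ over its leg. Solving the diagonally dominant equations on the two legs gives
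\begin{equation}
\tau_j\psi_j=\frac{\psi_{j^+}}{G^+}+\frac{b^{\,j-j^-}\psi_{j^-}}{G^-}+O(\|H\psi\|_\infty),\qquad \tau_j=V_j-v^+-v^-=O(\lambda).
\label{schur}
\end{equation}

In case (B) we consider only $|\sin\epsilon|\ge1/\lambda$ and actions $|I|\le2R$. Then $\gamma|I|=O(\lambda^{-2})$ for small $\delta$. If $K|\sin\theta_j|\le\sqrt K/\lambda$, Eq.~(\ref{rec}) gives $\theta_{j+1}+\theta_{j-1}=\pm\epsilon+O(\lambda^{-2})$ modulo $2\pi$, so $j$ has a strong neighbor. Call a leg {\it soft} if it consists of a single time that is not strong. In a leg without strong times, every time must have $K|\sin\theta|>\sqrt K/\lambda$. Consequently
\begin{equation}
|G|\ge\frac{\sqrt K}{C\lambda}\ \hbox{ on soft legs},\qquad |G|\ge\frac{K}{C\lambda^2}\ \hbox{ on all other nonempty legs}.
\label{legs}
\end{equation}
Moreover, if two critical times are joined by an empty or soft leg, both of their outer neighbors are strong.

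We divide groups into {\it clusters}. A group with one or two members is one cluster. In case (B), a larger group is divided by joining two consecutive members when their leg is empty, or when it is soft and $|\tau\tau'|G^2<\lambda^4$. By the preceding paragraph every cluster is a singleton or a pair. Its determinant is $\Delta=\tau$ for a singleton, and $\Delta=\tau\tau'-b^k/G^2$ for a pair at distance $k$. A {\it resonance} is any of the following:
\begin{itemize}
\item[(i)] a cluster with $|\Delta|<K^{-5}$;
\item[(ii)] in case (A), three consecutive members of a group;
\item[(iii)] in case (B), two consecutive clusters of a group with $|\Delta\Delta'|G^2<\lambda^4$, where $G$ belongs to the leg between them.
\end{itemize}
Each resonance is determined by a bounded number of consecutive phases. We say that it occurs in a time interval if that interval contains all these phases.

\medskip
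\noindent{\bf Lemma 1.} {\it There is a bounded $m_1$ such that, if $j$ is noncritical or no resonance occurs in $[j-m_1,j+m_1]$,}
\begin{equation}
|\psi_j|\le\frac C\lambda\,M+K^6\|H\psi\|_\infty,\qquad M=\max_{|i-j|\le m_1}|\psi_i| .
\label{maxp}
\end{equation}

\noindent{\it Proof.} At a noncritical time, divide by $V_j$. For a cluster put $Z=|\Delta|^{1/2}\max|\psi|$, with the maximum taken over its members. The block of Eq.~(\ref{schur}) belonging to the cluster has an inverse of norm at most $C\lambda/|\Delta|$. A leg that does not end at a critical time has $|G|\ge K^8$. Without resonances we therefore have
\[
Z\le\frac C\lambda\sum Z'+C\lambda K^{5/2}\big(K^{-8}M+\|H\psi\|_\infty\big),
\]
where the sum runs over the at most two adjacent clusters of the group. Iterate this a bounded number $r$ of times, with $(2C/\lambda)^r\le K^{-4}$. Bound the remaining $Z'$ by $C\lambda M$, and multiply by $|\Delta|^{-1/2}\le K^{5/2}$. \hfill$\square$
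\medskip

By repeated use of Eq.~(\ref{maxp}), a solution of $H\psi=0$ grows by a factor $(\lambda/C)^r$ within distance $rm_1$ of a given time, in at least one direction. The derivative from time $j$ to time $i$ has norm at most $b^{-j}\|DF^i\|\|DF^j\|$, where derivatives are taken along the noisy orbit. We can thus fix a bounded $L\ge\max(40,3m_1)$ such that
\begin{equation}
\max_{j<L}\|DF^j\|\ge\sigma^{-4}
\label{growth}
\end{equation}
whenever $[0,L)$ contains no resonance. The same holds, with no restriction on $\epsilon\in[K,K+1]$ or on the action, if it contains no critical time. Let $\chi(z)$ be the probability that the noisy orbit of $z=(\theta,I)$ has a resonance in $[0,L)$.

\medskip
\noindent{\bf Lemma 2.} {\it Put $p=K^{-3}$ in case (A) and $p=K^{-5}$ in case (B). Then
\[
\int d\epsilon\int_{|I|\le R}\chi\,dz\preceq Rp ,
\]
where the outer integral is over the $\epsilon\in[K,K+1]$ with $|\sin\epsilon|\ge1/\lambda$.}
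\medskip

\noindent{\it Proof.} Fix the noise. Fix also the position of the resonance and the lengths of the legs involved, for which there are boundedly many choices. Since $F$ multiplies area by $b\ge1/2$, we may measure area at any of the times involved. It suffices to bound the volume in $(\theta_j,\theta_{j+1},\epsilon)$ by $\preceq p$ when $(\theta_j,\theta_{j+1})$ lies in a given square of side $2\pi$, because $O(R)$ squares cover the region.

Label three consecutive members of a group by $1,2,3$, and place the square at $2$. Let $x_i$ be their phases, and $x_i^\pm$ the phases one step later and earlier. An {\it itinerary} records, for every time from $1$ to $3$, the component of $\{\theta\in\mathbb R:K|\sin\theta|<\lambda\}$, or of its complement, that contains the phase. Its weight $w$ is the supremum of $1/|G_{12}G_{23}|$ over the configurations considered.

Sum the weights outward from $2$. Given two consecutive components, the next one confines $K\cos\theta$ at the middle time to an interval of bounded length, and these intervals have bounded overlap. On the $k$th interval counted from $\pm K$ we have $|V|\ge\sqrt{Kk}/C$, apart from boundedly many $k$. Since $\sum_{k\le CK}(Kk)^{-1/2}\le C$, we obtain the first of the bounds
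\begin{equation}
\sum w\le C,\qquad \sum w\preceq\Gamma/K\quad\hbox{if leg 12 is soft and }\Gamma\le|G_{12}|<2\Gamma .
\label{weights}
\end{equation}
For the second, the soft leg allows $O(1+\Gamma^2/K)$ intervals, each of weight at most $1/\Gamma$, and $K\preceq\Gamma^2$ by Eq.~(\ref{legs}).

We claim that on one itinerary the volume has density at most $Cw$ in the variables $(x_1,x_2,x_3)$, and at most $CwK^{-3}$ in the variables $(\tau_1,\tau_2,\tau_3)$. Write $[X]$ for the absolute difference of a quantity $X$ between two configurations of the itinerary, and put $d=\max_i[x_i]$. By the mean value theorem and diagonal dominance, phases in legs 12 and 23 differ by at most $C(d+[\epsilon])/\lambda$. In Eq.~(\ref{rec}) at time $2$ the coefficient of $\epsilon$ is close to $\pm1$, so $[\epsilon]\le C\lambda d$. The equations at $1$ and $3$ then give $[x_i^\pm]\le C\lambda d$. In particular $(x_1,x_2,x_3)$ determines the configuration. At fixed $x_2$ and $\epsilon$ we have $\partial x_3/\partial x_2^+=G_{23}$. At fixed $x_2$ and $x_3$, the derivative $dx_1/d\epsilon$ is $G_{12}(\pm1+O(1/\lambda))$ times a bounded power of $b$. This proves the first density bound.

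For the second we must also control the outer legs, whose itineraries are not fixed. Along a forward leg put $d_j=\min(1,[\theta_j]+[\theta_{j-1}]+[\epsilon])$, and mark the second configuration with a hat. The inequality $|\cos x-\cos y|\le(|\sin x|+|\sin y|)|x-y|$, valid for $|x-y|\le1$, yields
\[
d_{j+1}\le C(|V_j|+|\hat V_j|)d_j .
\]
The tails $v_j=b/(V_j-v_{j+1})$ of the continued fraction satisfy $[v_j]\le C(Kd_j+[v_{j+1}])/|V_j\hat V_j|$. Induction from the far end gives $[v_j]\le CK\lambda^{-2}d_j$. Backward legs are treated alike, so every $v^\pm$ obeys $[v^\pm]\le CKd/\lambda$. At a critical time $V$ has slope $\pm K(1+o(1))$ in the phase. Hence $\max_i[\tau_i]\ge Kd/2$, which proves the claim.

The same argument applies at fixed $\epsilon$ to two members, with coordinates $(x_1,x_2)$, and to one member, with $x_1^+$ held fixed. After summing over itineraries, the joint density of $k\le3$ consecutive $\tau$'s in a group is thus at most $CK^{-k}$. This settles (ii), and (i) for singletons.

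For a pair write $\Delta=\tau_1\tau_2-\rho^2$. On an itinerary, $\rho$ is a function of the $\tau$'s with Lipschitz constant $O(\lambda^{-2})$, because $[V]\le CKd$ in the leg. With $s_\pm=(\tau_1\pm\tau_2)/2$, the condition $|\Delta|\le\kappa$ implies
\[
\Big||s_+|-\sqrt{s_-^2+\rho^2}\Big|\le\kappa/|s_-| .
\]
For fixed $s_-$, and fixed $\tau_3$ if a third member is included, this confines $s_+$ to a set of length $C\min(\lambda,\kappa/|s_-|)$. So the area in $(\tau_1,\tau_2)$ is $\preceq\kappa$ for $\kappa\ge K^{-5}$. This settles (i) for pairs.

In (iii) the leg between the clusters is not empty. Nor is it soft, for then both clusters would be singletons and would have been joined. Therefore $|\Delta\Delta'|\preceq K^{-2}$ by Eq.~(\ref{legs}). If at most one cluster is a pair, both lie among three consecutive members of the group. The corresponding volume in $(\tau_1,\tau_2,\tau_3)$ is $\preceq K^{-2}$ by the last estimate, and the density $CK^{-3}$ gives $K^{-5}$.

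There remain two pairs, 12 and 34, with $|\Delta_{12}\Delta_{34}|\preceq K^{-2}$. The phases $x_1^-,x_2^+,x_3^-,x_4^+$ are strong. The pairs may be interchanged by reading Eq.~(\ref{rec}) backward, which changes only factors of $b$. Fix an itinerary of $1,2,3$ and one resonant configuration on it, with nonlinearity $\epsilon_0$. In the rest of this proof, ``up to $X$'' means with an error $\preceq X$.

Among resonant configurations of the itinerary, $d=O(\lambda/K)$. So $\epsilon$ and the $x_i^\pm$ with $i\le3$ are constant up to $1/K$. By Eq.~(\ref{rec}), a phase in leg 12 or 23 is then constant up to $1/(K|V|)$. In particular $x_2^+$ and $x_3^-$ are constant up to $K^{-2}$. A continued fraction starting at a strong time equals $b/V+O(V^{-2})$. It is zero up to $1/K$ and, for members $1,2,3$, constant up to $K^{-2}$.

Let $t_3$ be the linearization of $1+b-\epsilon_0\sin x_3$ at the nearest multiple of $\pi$. Define $t_1$ and $t_2$ likewise, but subtract the reference value of $v^++v^-$. Then $|t_i|\le C\lambda$, and the density in $(t_1,t_2,t_3)$ is at most $CwK^{-3}$. If leg 12 is empty, $\Delta_{12}=t_1t_2-b$ up to $K^{-2}$. If it is soft with $\Gamma\le|G_{12}|<2\Gamma$, then $\Delta_{12}=t_1t_2-{\rm const}$ up to $\Gamma^{-3}+K^{-2}\preceq1/(K\Gamma)$. Taylor expansion of Eq.~(\ref{rec}) at time $3$ gives
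\begin{equation}
\epsilon_0x_3^+=\pm t_3^2/2\pm\epsilon_0\epsilon+{\rm const}\qquad\hbox{up to }1/K .
\label{fold}
\end{equation}
By the equation at time $2$, the pair $(t_1,t_2)$ determines $\epsilon_0\epsilon$ up to $1/K$. If leg 12 is empty, this value is $\pm q_1+{\rm const}$, with $q_1=bt_1\pm t_2^2/2$. If leg 34 is empty, then $x_4=x_3^+$, and Eq.~(\ref{fold}) yields
\[
\Delta_{34}=t_3(q\pm t_3^2/2)-b\quad\hbox{up to }1/K,\qquad q=\pm\epsilon_0\epsilon+{\rm const}=O(\lambda^2).
\]

For $a\in[1/4,1]$, $|q|\preceq1$ and $\kappa\ge K^{-3}$, let $A_\kappa(q)$ be the length of $\{|t|\le C\lambda:|t(q\pm t^2/2)-a|\le\kappa\}$. If $\kappa<1/8$, then on this set $1/|t|\preceq1$ and $|q-(a/t\mp t^2/2)|\preceq\kappa$. The function $a/t\mp t^2/2$ has a single critical point, with second derivative $\mp3$. Calling its critical value $q_*$, we get $A_\kappa(q)\preceq\kappa(\kappa+|q-q_*|)^{-1/2}$. This bound is trivial for $\kappa\ge1/8$. Hence
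\begin{equation}
\sup A_\kappa\preceq\sqrt\kappa,\qquad\Big(\int A_\kappa^2\,dq\Big)^{1/2}\preceq\kappa .
\label{cubic}
\end{equation}
Three cases remain.

{\it Both legs are empty.} Assume $|\Delta_{12}|\le|\Delta_{34}|$. For one of $O(\ln K)$ dyadic values $\kappa\in[1/K,C\lambda^2]$ we have $|\Delta_{34}|\le\kappa$ and $|\Delta_{12}|\preceq K^{-2}/\kappa$. These thresholds absorb the errors above. Use coordinates $(q_1,t_2,t_3)$, in which $b(t_1t_2-b)=t_2(q_1\mp t_2^2/2)-b^2$. For fixed $q_1$, one condition involves only $t_2$ and the other only $t_3$. The Cauchy-Schwarz inequality in $q_1$ and Eq.~(\ref{cubic}) give a volume $\preceq K^{-2}$.

{\it Leg 12 is soft and leg 34 is empty.} The rule for joining gives $|\Delta_{12}|\preceq\Gamma^{-2}$. The part with $|\Delta_{12}|\le1/(K\Gamma)$ has volume $\preceq1/(K\Gamma)$. On a dyadic range $|\Delta_{12}|\asymp\kappa\ge1/(K\Gamma)$, the area in $(t_1,t_2)$ is $\preceq\kappa$. There $|\Delta_{34}|\preceq K^{-2}/\kappa$, a threshold that absorbs the error $1/K$ because $\kappa\preceq1/K$. By Eq.~(\ref{cubic}) the volume is $\preceq\kappa\cdot K^{-1}\kappa^{-1/2}\preceq1/(K\Gamma)$.

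{\it Both legs are soft.} The area in $(t_1,t_2)$ is $\preceq\Gamma^{-2}$. We show that $t_3$ is then confined to length $\preceq K^{-1/2}$, which again gives a volume $\preceq1/(K\Gamma)$. We have $|\tau_3\tau_4|\preceq1/K$, and the four continued fractions involved are $\preceq K^{-1/2}$. So either $|t_3|\preceq K^{-1/2}$, or $x_4$ equals one of $\preceq1$ fixed points up to $K^{-3/2}$. In the latter case fix $(t_1,t_2)$, and let $X(t_3)$ be the quadratic approximation to $x_3^+$ from Eq.~(\ref{fold}). Put $f(x)=(1+b)x+\epsilon\cos x$, with $\epsilon$ frozen at one admissible value. Then
\[
x_4=f(X(t_3))-bx_3+{\rm const}\qquad\hbox{up to }|G_{34}|K^{-2}.
\]
For $|t_3|\le C\lambda$ the right side has second derivative $\pm G_{34}/\epsilon_0+O(\lambda^2/K)$ in $t_3$, where $G_{34}$ is the reference value. The allowed length is therefore $\preceq(K^{-1/2}/|G_{34}|+1/K)^{1/2}\preceq K^{-1/2}$.

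Multiplying by $CwK^{-3}$ and summing with Eq.~(\ref{weights}), over dyadic $\Gamma$ where needed, gives $\preceq K^{-5}$ in all three cases. \hfill$\square$
\medskip

We now introduce the auxiliary chain. Let $\mathcal B$ be the set of points whose noisy orbit violates Eq.~(\ref{growth}) with probability greater than $1/\lambda$. The {\it chain} $z_n$ follows the noisy dynamics, with one extra operation before the noise at times divisible by $L$. A uniform phase $\theta'$ is drawn, and $(\theta,I)$ is {\it reset} to $(\theta',I)$ if either of these two points lies in $\mathcal B$. The rule is symmetric, so it preserves exactly the uniform measure on each circle $I={\rm const}$.

An {\it arc} is a graph $I=g(\theta)$ with $|g'|\le2$ over an interval of length $2\pi$, carrying the uniform probability in $\theta$. Circles are arcs.

\medskip
\noindent{\bf Lemma 3.} {\it The following hold for the chain, for any starting time and any bounded $s\ge1$.

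(a) From an arc, the law after $s$ steps is within $C/\lambda$ of a mixture of arcs. The probability of a critical time or a reset during these steps is at most $C/\lambda$.

(b) From two arcs over the same interval with $|g-\hat g|\le4\pi$, the laws of the action after $s$ steps, and the laws of the state after $L$ steps, are within $C/\lambda$ of each other.

(c) From any point, the law after $2L$ steps is within $C/\lambda$ of a mixture of arcs.}
\medskip

\noindent{\it Proof.} First ignore resets and fix the noise, which only translates arcs. On an arc the new phase is $f(\theta)=\theta+bg(\theta)+\epsilon\cos\theta$. Discard the set $|\sin\theta|<K^{-1/3}$, and cut the rest into branches mapped onto intervals $[2\pi k,2\pi k+2\pi]$. Discard also the boundedly many incomplete branches. Each branch has length $O(K^{-2/3})$, and $f'$ has relative variation $O(K^{-1/3})$ on it. Its image is the graph $I=\theta-f^{-1}(\theta)$, of slope $1+O(K^{-2/3})$. So the image of the arc is within $CK^{-1/3}$ of a mixture of arcs.

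By iteration, a critical time occurs within $L$ steps with probability $O(K^{-1/3})$. Markov's inequality then shows that every arc gives $\mathcal B$ mass at most $C\lambda K^{-1/3}\le1/\lambda$. This bounds the probability of a reset and proves (a).

For (b), use the same noise and match branches with the same $k$ on the same interval of monotonicity. Matched branches are $O(K^{-2/3})$ apart, so their masses agree up to a factor $1+O(K^{-1/3})$. The distance between their images is at most $CK^{-2/3}\sup|g-\hat g|$. Since the slopes are $1+O(K^{-2/3})$, the laws of the action on matched images are within $CK^{-2/3}$. After $L-1$ steps the distance is below $\sigma/K$, and the next noise merges the two laws up to $O(1/K)$.

For (c), it suffices by (a) to consider $L$ steps from a time divisible by $L$. A point of $\mathcal B$ is reset to a circle. Any other point is reset with probability at most $1/\lambda$, so we follow its noisy orbit. Fix all noise vectors except the first. Slice the first noise disc into chords parallel to an independent uniform direction, and parametrize a chord affinely by $y\in[0,1]$. Put $S_j=|d\theta_j/dy|$, and let $t$ be the first $j$ with $S_j\ge1$. When Eq.~(\ref{growth}) holds, all directions outside a set of measure $O(\sigma)$ are expanded by $\sigma^{-3}$. Chords shorter than $3\sigma^2$ have probability $O(\sigma)$. Hence $t<L$ with probability $1-O(1/\lambda)$.

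We use the uniform finiteness theorem \cite{DM}: in a family of subsets of $\mathbb R$ definable from polynomials and analytic functions restricted to compact boxes, the number of components is bounded independently of the parameters. On a component of $\{t>j\}$, each of $\theta_0,\dots,\theta_j$ varies by at most $1$. After subtracting constant multiples of $2\pi$, the function $\theta_{j+1}(y)$ therefore belongs to one such definable family, with $\epsilon$, $b$, the noise and all constants as parameters. By induction, $\{t<L\}$ is a union of boundedly many intervals on which $t$ is constant and $S_t$ is monotone.

At time $t$, each of these intervals is mapped onto a graph of slope at most $2$, because $S_{t-1}<S_t$. The graph carries the monotone density $1/S_t\le1$. Apply the cutting of part (a) to it. The density has bounded integral and bounded variation, so the discarded mass and the cost of making it constant on each branch are $O(K^{-1/3})$. Part (a) handles the remaining steps. \hfill$\square$

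\medskip
\noindent{\bf Lemma 4.} {\it Put $s_*=2T\ln^2K$.

(a) If the chain starts on a circle at any time, the law of its action after $s\le s_*$ steps is within $\ell/\lambda$ of the random phase law. If it starts at a point with action $I$ and $2L\le s\le s_*$, that law is within $\ell/\lambda$ of a mixture of random phase laws of length $s-2L$, with initial actions $b^{2L}I+O(K)$.

(b) There is a bounded $s_0$ such that, for any initial law, any function $0\le h\le1$ and any $n\ge s_0$,}
\begin{equation}
{\rm E}\,h(z_n)\le\frac{\ell}{\sqrt{\min(n,T)}}\Big(\frac1K\int h\,dz+K^{-5}\Big).
\label{occ}
\end{equation}

\noindent{\it Proof.} Fix $n$ and a function $h$ with $|h|\le a$. Put $h_s(z)={\rm E}[h(z_n)\,|\,z_{n-s}=z]$, and let $\bar h_s(I)$ be its phase average. Let $\omega_s$ and $\bar\omega_s$ be the largest differences of $h_s$ and of $\bar h_s$ between points whose actions differ by at most $K$. Then $|h_s-\bar h_s|\le\omega_s$ and $\omega_{s+1}\le C\omega_s$.

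Compare an arc with the circles through its points, using Lemma 3(b). The average of $h_s-\bar h_s$ over any arc is then $O(e_s)$, where $e_s=\omega_{s-L}/\lambda$ for $s\ge L$. For $s<L$ we take $e_s=a$ in general, and $e_s=a/\lambda$ if $h$ depends only on $I$. In all cases $\omega_s/\lambda\le Ce_s$. Lemma 3(c) gives
\begin{equation}
\omega_{s+2L}\le C(\bar\omega_s+e_s).
\label{osc}
\end{equation}

Let $u$ be a signed measure of actions, with uniform phase, and let $\nu$ be its image under one step of the chain. We claim that
\begin{equation}
\Big|\int(h_s-\bar h_s)\,d\nu\Big|\le Ce_s\min(\|u\|,K\|u'\|).
\label{onestep}
\end{equation}
The bound with $\|u\|$ follows from Lemma 3(a). For the other, note that the reset leaves the measure unchanged and the noise replaces $u$ by a convolution $\tilde u$. In coordinates $(\alpha,I)$ with $\theta=\alpha+I$, the density of $\nu$ is $(2\pi b)^{-1}\tilde u((I-\epsilon\cos\alpha)/b)$. Subtract $(2\pi b)^{-1}\tilde u(I/b)$, against which $h_s-\bar h_s$ integrates to zero. The difference has norm at most $CK\|u'\|$, and its $I$-derivative has norm at most $C\|u'\|$. Each line $\alpha={\rm const}$ is a union of arcs, and making the difference constant on each arc costs $C\|u'\|\omega_s$. This proves Eq.~(\ref{onestep}).

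Let $u_t$ be the random phase evolution of $u_0$, including the noise in the action. Telescoping Eq.~(\ref{onestep}) yields
\begin{equation}
\Big|\int\bar h_s\,du_0-\int\bar h_0\,du_s\Big|\le C\sum_{t<s}e_{s-1-t}\min(\|u_t\|,K\|u_t'\|).
\label{duhamel}
\end{equation}
First let $u_0$ be the difference of two unit point masses at distance at most $K$. By Eq.~(\ref{smooth}), for $t\le s_*$ we have $\|u_t\|\le\ell/\sqrt{t+1}$, and the minimum in Eq.~(\ref{duhamel}) is at most $\ell/(t+1)$. Thus $|\int\bar h_0\,du_s|\le\ell a(s+1)^{-\mu}$ with $\mu=1/2$. If also $\int|h|\,dz\le CaK$, we may take $\mu=1$, because $\sup|u_s|\le\|u_s'\|$. Equations (\ref{osc}) and (\ref{duhamel}) show that $W=\max_{s\le s_*}(s+1)^\mu\omega_s$ satisfies $W\le\ell a+\ell W/\lambda$. Therefore
\begin{equation}
\omega_s\le\ell a(s+1)^{-\mu},\qquad s\le s_* .
\label{grad}
\end{equation}

Now let $u_0$ be a single point mass, so that the minimum in Eq.~(\ref{duhamel}) is at most $\ell/\sqrt{t+1}$. If $h$ depends only on $I$, Eq.~(\ref{grad}) with $\mu=1/2$ bounds the right side by $\ell a/\lambda$. The noise shifts the action by at most $s_*\sigma$. This changes the law of one kick $\epsilon\cos\phi$, and hence the random phase law, by $O(\sqrt{s_*\sigma})$. Part (a) follows for circles. For points, use Lemma 3(c) and the bound $O(e_s)$ on arcs.

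For (b), put $M_s=\sup h_s$, which is nonincreasing. Lemma 3(c), followed by ten steps of Eq.~(\ref{onestep}), gives for bounded $s$
\[
M_{s+3L+10}\le\frac CK\int h\,dz+\frac C\lambda M_s .
\]
Here we used $\sup u_{10}\le C/K$ and $\int h_s\,dz=b^{-s}\int h\,dz$. After a bounded number of repetitions, $M_s\le a:=C(K^{-1}\int h\,dz+K^{-5})$. Take this $h_s$ as the new final function. Equations (\ref{duhamel}) and (\ref{grad}) with $\mu=1$ bound its expectation by $\ell a/\sqrt r$ after $r\le T$ further steps. Monotonicity of $M_s$ covers longer times. \hfill$\square$
\medskip

Lemma 4(a) extends to all $n\le N$ for our initial circle, with $|I_0|\le\lambda K\sqrt T$. Indeed, if $n>s_*$ then $T=\lceil1/\gamma\rceil$. Condition on the state at time $n-\lfloor s_*\rfloor$, whose action is at most $K^7$ in modulus. The remaining steps contract the contribution of this action by at least $e^{-\ln^2K}$, so by Eq.~(\ref{smooth}) it does not matter. The same is true of the random phase process.

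We next show that resets and resonances are unlikely. Let $\mathcal E$ consist of the $\epsilon$ for which $|\sin\epsilon|<1/\lambda$, or for which $\int_{|I|\le R}\chi\,dz$ exceeds $\lambda$ times the bound of Lemma 2. Its measure is $O(1/\lambda)$. From now on $\epsilon\notin\mathcal E$.

The chain stays in $|I|\le R$ up to time $N$ with probability at least $1-1/K$. To see this, put $D=\lambda K\sqrt T$ and, from any starting state, $X_s=I_s-b^sI_0$. Lemma 4(a) and Chebyshev's inequality give ${\rm P}(|X_s|>D)\le\lambda^{-1/2}$ for $s\le T$. Since $b^T\ge1/8$, stopping at the first exceedance gives
\[
{\rm P}\big(\max_{s\le T}|X_s|>16D\big)\le2\,{\rm P}(|X_T|>D)\le2\lambda^{-1/2}.
\]
By the strong Markov property, the level $17kD$ is exceeded with probability at most $(2\lambda^{-1/2})^k$, which is below $K^{-6}$ for a bounded $k$. Take a union bound over blocks of length $T$. If there is more than one block then $b^T\le1/e$, so the deviations add up geometrically to at most $CD$, and $|I_n|\le R$.

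On $|I|\le R$, a point of $\mathcal B$ has $\chi>1/\lambda$. The probability of a reset from $z$, integrated over this region, is therefore at most $2\lambda\int_{|I|\le R}\chi\,dz\preceq Rp$. Apply Eq.~(\ref{occ}) to this probability and to $\chi$, both restricted to $|I|\le R$, and sum over $s_0\le n\le N$. The sum is
\begin{equation}
\preceq\frac N{\sqrt T}\Big(\frac{Rp}K+K^{-5}\Big)\preceq Np\le K^{-\eta}.
\end{equation}
We now fix $\delta$ so small that this is at most $1/\lambda$. Lemma 3(a) covers the first $s_0$ steps, and Lemma 3(a,c) covers critical times in the first and last $L$ steps. Until its first reset the chain is the noisy orbit. Thus, for each $n\le N$, the action of the noisy orbit is within $\ell/\lambda$ of the random phase law. Moreover, with probability $1-O(1/\lambda)$ this orbit is {\it good}: it has no resonance in $[0,n)$ and no critical time within $L$ steps of either end.

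It remains to remove the noise. Fix the noise vectors and a good noisy orbit, with final action $J$. Its phases solve Eq.~(\ref{rec}) for $0\le j<n$ with boundary conditions
\[
\theta_{-1}=\theta_0-I_0,\qquad\theta_n=\theta_{n-1}+J .
\]
The Jacobian matrix $\tilde H$ of this system is $H$ with its two end diagonal entries changed by $O(1)$. Lemma 1 applies to it and gives $\|\tilde H^{-1}\|_\infty\le2K^6$. The second derivatives of the system are $O(K)$. By the contraction principle, the system with $\zeta=0$ has a solution within $CK^6\sigma=CK^{-14}$ in the maximum norm. For either system, the solution is unique within distance $K^{-8}$. We have found a true orbit with the same initial action $I_0$ and the same final action $J$.

The map from the noisy to the true initial phase is injective on good orbits. Indeed, two noisy orbits shadowed by the same true orbit have the same $J$ and are $O(K^{-14})$ apart, so they coincide. The map is also locally the restriction of a smooth map. For both systems, the derivative of $J$ with respect to the initial phase is the determinant of the Jacobian matrix, since both obey the same three-term recursion. The two matrices differ by a diagonal matrix of size $O(K^{-13})$. The ratio of their determinants is thus $(1+O(K^{-7}))^n=1+O(K^{-2})$, and this ratio is the derivative of our map. Changing variables and averaging over the noise, we obtain for every Borel set $U$
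\[
{\rm P}_{\rm true}(I_n\in U)\ge(1-CK^{-2})\,{\rm P}_{\rm noisy}(J\in U,\ \hbox{good})\ge{\rm P}_{\rm noisy}(J\in U)-C/\lambda .
\]
The same holds for the complement of $U$. This proves the Theorem, with $c=\delta/2$. \hfill$\square$
\medskip

We turn to the consequences for the transition. The random phase law has root mean square
\begin{equation}
I_{rms}(n)=\sqrt{b^{2n}I_0^2+\epsilon^2\,\frac{1-b^{2n}}{2\gamma(2-\gamma)}},
\label{rms}
\end{equation}
and its fourth moment is at most $CI_{rms}^4$. Equation (\ref{rms}) is the discrete form of Eq.~(3) of \cite{Source}, where the observable is an average over $M$ particles. By the Theorem, $M$ deterministic particles with independent initial phases can be coupled at time $n$ to $M$ random phase particles, with failure probability at most $MK^{-c}$. For $1\ll M\ll K^c$, the ratio of their root mean square action to Eq.~(\ref{rms}) therefore tends to $1$ in probability. For the infinite ensemble, discard the particles with $|I_n|>K^{c/4}I_{rms}$, which are a fraction $O(K^{-c})$. The rest obey Eq.~(\ref{rms}) with relative error $O(K^{-c/2})$.

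The regimes can now be read off. For $I_0=0$ and $\gamma n\ll1$ we have $I_{rms}\simeq(n\epsilon^2/2)^{1/2}$, so the growth exponent is $\beta=1/2$. For $\gamma n\gg1$ the curve saturates at $\epsilon/\sqrt{2\gamma(2-\gamma)}$. As $\gamma\to0$ this scales as $\epsilon^{\alpha_1}\gamma^{\alpha_2}$, with $\alpha_1=1$ and $\alpha_2=-1/2$. The two regimes meet at $n_x\propto\epsilon^{z_1}\gamma^{z_2}$, with $z_1=0$ and $z_2=-1$. A small nonzero $I_0$ adds a crossover at $n\simeq2I_0^2/\epsilon^2$, and an $I_0$ far above saturation decays as $b^n$. The main crossover and the saturation lie within the proved time range whenever $\gamma\ge K^{-5+2\eta}$, since then $\gamma N\to\infty$.

The Theorem also identifies the diffusion equation. Let $K\to\infty$ and $\gamma\to0$ in this range, with $x=\gamma n>0$ and $y_0=I_0\sqrt\gamma/\epsilon$ fixed. The central limit theorem applies to the independent kicks, and Eq.~(\ref{smooth}) upgrades it to convergence in $L^1$. Hence the density of $y=I_n\sqrt\gamma/\epsilon$ for the deterministic mapping converges in $L^1$ to
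\begin{equation}
P(y,x)=\sqrt{\frac{2}{\pi(1-e^{-2x})}}\exp\Big[-\frac{2(y-y_0e^{-x})^2}{1-e^{-2x}}\Big],
\qquad
\frac{\partial P}{\partial x}=\frac{\partial(yP)}{\partial y}+\frac14\frac{\partial^2P}{\partial y^2}.
\end{equation}
Unlike that of the Gaussian in \cite{Source}, the center relaxes to zero. At $\gamma=0$ the same argument shows that the density of $(I_n-I_0)/(\epsilon\sqrt{n/2})$ converges to the standard Gaussian for $1\ll n\le K^{5-\eta}$ and $\epsilon\notin\mathcal E$.

In conclusion, for most large nonlinearities the scaling function and the critical exponents of the transition follow from the deterministic dynamics, down to dissipations of order $\epsilon^{-5+2\eta}$. The result is asymptotic in $\epsilon$, and we have not computed $c$ or how large $K$ must be. It makes no claim about the excluded parameters, about infinite times, or about the untruncated second moment of the infinite ensemble, to which rare ballistic orbits may contribute. Whether the exponent $5$ can be raised remains open.

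\end{document}
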